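\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gt}{\widetilde\Gamma}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ut}{\mathcal U_{\rm tan}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

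\begin{document}
\title{Exact controllability and feedback stabilization of Boussinesq and Navier--Stokes systems by purely tangential boundary controls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the Boussinesq and Navier--Stokes systems in a smooth bounded domain of dimension two or three with an impermeable wall. The fluid is controlled by sliding an arbitrarily small portion of the wall and, in the Boussinesq case, by heating that portion. There is no interior control. We prove that tangential controls reproduce, to any accuracy, the effect of smooth blowing and suction of any size. We deduce local exact controllability to every smooth trajectory, and local exponential stabilization of every equilibrium, at any rate, by a finite dimensional, nonlinear, sampled feedback. If the whole wall may slide, exact controllability is global and holds in arbitrarily short time. No spectral, geometric or genericity assumption is made. The mechanism is necessarily nonlinear: we construct an unstable equilibrium in the disk for which the Oseen unique continuation property fails, even with over-determination on the entire boundary.
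\end{abstract}

\section{Introduction}

\subsection{Boundary controlled Boussinesq equations}

Let $\Omega\subset\R^d$, $d=2,3$, be bounded and connected, with $C^\infty$ boundary $\Gamma$ and outward unit normal $n$. Let $\Gt$ be any nonempty open subset of $\Gamma$. The velocity $y$, temperature $\theta$ and pressure $\pi$ satisfy
\begin{equation}\label{sys}
\left\{\begin{aligned}
y_t-\nu\Delta y+(y\cdot\nabla)y-\gamma\theta e_d+\nabla\pi&=f(x)&&\text{in }(0,T)\times\Omega,\\
\theta_t-\kappa\Delta\theta+y\cdot\nabla\theta&=g(x)&&\text{in }(0,T)\times\Omega,\\
\dv y&=0&&\text{in }(0,T)\times\Omega,\\
y=v,\quad\theta&=u&&\text{on }(0,T)\times\Gamma,\\
y(0)=y_0,\quad\theta(0)&=\theta_0&&\text{in }\Omega.
\end{aligned}\right.
\end{equation}
Here $\nu,\kappa>0$, $\gamma\in\R$, $e_d=(0,\dots,0,1)$, and $f,g$ are smooth on $\overline\Omega$. The control pair $\{v,u\}$ is supported in $\Gt$. We call it \emph{tangential} if
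\[
v\cdot n=0\quad\text{on }(0,T)\times\Gamma .
\]
All statements and proofs below remain valid for the Navier--Stokes equations, after deleting $\theta$ and $u$. By rescaling time and velocity we take $\nu=1$.

\medskip\noindent\textbf{Notation.} We write $Y=\{y,\theta\}$ and $b=\{v,u\}$. For such pairs, $Y\cdot\nabla$ means $y\cdot\nabla$, and divergence and normal trace refer to the velocity part. We put $\cD=\operatorname{diag}(1,\dots,1,\kappa)$ and, for a compact time interval $I$,
\[
H=L^2_\sigma(\Omega)\times L^2(\Omega),\qquad X=H\cap H^1_0(\Omega),\qquad W(I)=L^2(I;H^2)\cap H^1(I;L^2)\cap C(I;H^1).
\]
A solution is \emph{strong} if it lies in $W(I)$, and \emph{smooth} if it lies in $C^\infty(I\times\overline\Omega)$. The $C^k$ norm of a function of $(t,x)$ involves both variables.

\medskip\noindent\textbf{Motivation: can a fluid be controlled without crossing its wall?} Lasiecka, Priyasad and Triggiani \cite{LPT1} stabilize \eqref{sys} by finite dimensional interior feedback. They present that result as a step toward stabilization by finite dimensional controls acting tangentially on a part of the boundary. The available general theorems on tangential control \cite{LT,LPT2} need an additional force inside the fluid, on a collar of $\Gt$. The reason is that a tangential control observes the shear stress of an adjoint eigenfunction but not its pressure, and unique continuation fails locally for such incomplete Cauchy data \cite{FL}. For this reason the strategy with no interior force is described in \cite{LPT2} as ideal but insufficient. We show that the obstruction is real for the linearized problem, and that the nonlinear problem always overcomes it.

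\subsection{Trajectories, equilibria and classes of controls}

A \emph{trajectory} is a smooth solution $\bar Y$ of \eqref{sys} with $b=0$. An \emph{equilibrium} $Y_e$ is a trajectory independent of time. We denote by $\cU(I)$ the space of pairs $b\in C_c^\infty(\mathring I\times\Gt)$ such that, at each time, $v\cdot n$ has zero integral over each connected component of $\Gt$. Its subspace of tangential pairs is $\Ut(I)$.

\subsection{A first description of the method}

A tangential wave travelling along the wall, with wavelength of order $\delta$, frequency $\delta^{-2}$ and amplitude of order $\alpha/\delta$, drives a jet of thickness $\delta$. The jet carries a flux $\alpha^2e$, where $e$ is the direction of propagation. If $\alpha$ varies along the wall, the jet takes in or releases fluid. The bulk then behaves as if the wall had normal velocity $\dv_\Gamma(\alpha^2e)$.

By Hardy's inequality the jet is stable when $|\alpha|\le\alpha_0$. The key point is that $\alpha_0$ \emph{does not depend on the surrounding flow}. Hence a second, much thinner jet can be placed under the first, then a third, and so on, until any prescribed flux is reached.

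\subsection{The translated problem and its linearization}

Let $Y$ be a smooth divergence free pair on $I=[t_0,t_1]$. Perturbations $w=\{z,w^\theta\}$ of $Y$ are governed by
\begin{equation}\label{tr}
\begin{gathered}
w_t-\cD\Delta w+(Y\cdot\nabla)w+(w\cdot\nabla)Y+(w\cdot\nabla)w+\{\nabla p-\gamma w^\theta e_d,0\}=F,\\
\dv z=0,\qquad w|_\Gamma=b,\qquad w(t_0)=w_0 .
\end{gathered}
\end{equation}
The \emph{linearized problem} about $Y$ is \eqref{tr} without the term $(w\cdot\nabla)w$. Unless stated otherwise, $F=0$. The known facts that we use about these problems are collected in Appendix \ref{app}.

\section{Main results}

\subsection{Tangential controls reproduce all Dirichlet controls}

\begin{thm}\label{T1}
Let $Y$ be a smooth solution of \eqref{sys} on $I=[t_0,t_1]$ with control $b\in\cU(I)$, of any size. Let $k\in\mathbb N$, $\eps>0$, and let $\Omega_0\subset\Omega$ be compact. Then there is a smooth solution $Y^*$ on $I$, with control in $\Ut(I)$, such that $Y^*=Y$ for $t$ near $t_0$ and
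\[
\norm{Y^*(t_1)-Y(t_1)}_{C^k(\overline\Omega)}+\norm{Y^*-Y}_{C^k(I\times\Omega_0)}\le\eps .
\]
\end{thm}

The proof occupies Sections \ref{S3} and \ref{S4}.

\subsection{Local and global exact controllability to trajectories}

\begin{thm}\label{T2}
Let $\Gt$ be any nonempty open subset of $\Gamma$. Let $T>0$, $k\ge2$, and let $\bar Y$ be a trajectory on $[0,T]$. There is $r>0$ with the following property. If $Y_0\in X$ and $\norm{Y_0-\bar Y(0)}_X\le r$, then there is a tangential control $b\in C^k([0,T]\times\Gamma)$, supported in $(0,T]\times\Gt$, for which \eqref{sys} has a strong solution with $Y(T)=\bar Y(T)$. Moreover $\norm b_{C^k}\le\norm{Y_0-\bar Y(0)}_X^{2/5}$.
\end{thm}

\begin{thm}\label{T3}
Let $\Gt=\Gamma$. Let $T>0$, $k\ge2$, and let $\bar Y$ be a trajectory on $[0,T]$. For \emph{every} $Y_0\in X$ there is a tangential control $b\in C^k([0,T]\times\Gamma)$ for which \eqref{sys} has a strong solution on $[0,T]$ with $Y(T)=\bar Y(T)$.
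\end{thm}

These results are proved in Sections \ref{S5} and \ref{S6}.

\subsection{Stabilization by a finite dimensional, localized, tangential feedback}

\begin{thm}\label{T4}
Let $\Gt$ be any nonempty open subset of $\Gamma$, let $Y_e$ be any equilibrium, and let $\gamma_0>0$. There exist $T,C,r>0$ and, for $1\le k\le K<\infty$,
\begin{itemize}
\item tangential actuators $b_k\in C_c^\infty(\Gt)$ and scalar functions $a_k\in C_c^\infty(0,T)$,
\item maps $c_k$ of the form $c_k(w)=(w,p_k)_H$ or $c_k(w)=\max\{(w,p_k)_H,0\}^{1/2}$, with $p_k\in H$,
\end{itemize}
such that the following holds. If $Y_0\in X$ and $\norm{Y_0-Y_e}_X\le r$, then \eqref{sys} with the feedback
\begin{equation}\label{fb}
b(t,x)=\sum_{k=1}^K c_k\big(Y(jT)-Y_e\big)\,a_k(t-jT)\,b_k(x),\qquad jT\le t<(j+1)T,\quad j=0,1,\dots,
\end{equation}
has a unique global strong solution, and
\begin{equation}\label{decay}
\norm{Y(t)-Y_e}_{H^1}+\norm{b(t)}_{C^2(\Gamma)}\le Ce^{-\gamma_0t}\norm{Y_0-Y_e}_X^{1/2},\qquad t\ge0 .
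\end{equation}
\end{thm}

The proof is given in Section \ref{S7}.

\begin{rmk}
Let $q>d$. The uncontrolled flow takes small perturbations in $L^q_\sigma\times L^q$ to small perturbations in $X$ at a fixed positive time. Thus, after a short wait, Theorems \ref{T2} and \ref{T4} also apply to small perturbations in the Besov state space of \cite{LPT1}.
\end{rmk}

\subsection{Failure of unique continuation, and optimality of the exponent $1/2$}

\begin{thm}\label{T5}
Consider the Navier--Stokes equations in the unit disk. There exist a smooth force $f$, an equilibrium $y_e\in C_c^\infty(\Omega)$, a number $\lambda>0$ and smooth $\varphi\not\equiv0$, $p$ such that
\begin{equation}\label{ucp}
\begin{gathered}
\lambda\varphi-\Delta\varphi-(y_e\cdot\nabla)\varphi+\textstyle\sum_j\varphi_j\nabla y_{e,j}+\nabla p=0,\quad\dv\varphi=0\quad\text{in }\Omega,\\
\varphi=0,\quad\nabla\varphi=0\quad\text{on all of }\Gamma .
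\end{gathered}
\end{equation}
Consequently the linearized problem about $y_e$ cannot be stabilized by tangential controls, even if $\Gt=\Gamma$. Moreover there is $c>0$ such that every global strong solution of the nonlinear problem with a tangential control and $y_0-y_e\in\R\varphi$ satisfies
\begin{equation}\label{lower}
\sup_{t\ge0}\norm{y(t)-y_e}_{L^2}\ge c\,\norm{y_0-y_e}_{H^1}^{1/2}.
\end{equation}
\end{thm}

Thus the exponent in \eqref{decay} cannot be raised in general, by any tangential strategy. The proof is given in Section \ref{S8}.

\subsection{Comparison with the literature}

\noindent\textbf{1.} Tangential stabilization of the Navier--Stokes equations in general domains goes back to Barbu, Lasiecka and Triggiani \cite{BLT}. The linear theory rests on the absence of nonzero solutions of over-determined problems such as \eqref{ucp}. Barbu and Lasiecka \cite{BL} proved this property for generic coefficients when $d=2$ and $\Gt=\Gamma$. Theorem \ref{T5} shows that the word ``generic'' cannot be removed. The papers \cite{LT,LPT2} treat all equilibria and small $\Gt$ by adding an interior control. For the Boussinesq system, \cite{LPT1,LPT3} act on the fluid in the interior. Theorem \ref{T4} needs neither an interior control nor a spectral hypothesis. On the other hand, the feedbacks of those papers are linear and static, and their data need not be $C^\infty$.

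\medskip\noindent\textbf{2.} Local exact controllability by interior controls is proved in \cite{FI,FGIP,Gu}. Extension of the domain turns these into boundary controls, but with a normal component. The same is true of the global results \cite{CF,FI}, which correspond to control on the whole boundary. Results with a reduced number of components, such as \cite{CL,NR,HS}, concern interior controls. In a periodic channel, \cite{CMR,CE} use the normal component alone. We know of no earlier exact controllability theorem for the nonlinear equations with tangential Dirichlet controls. We do not address J.-L.~Lions' problem of global controllability from a small $\Gt$; see \cite{CMS} for Navier conditions. Theorems \ref{T1} and \ref{T2} do show that a trajectory which can be reached by a smooth solution with control in $\cU$ can be reached, an arbitrarily short time later, with a tangential control.

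\medskip\noindent\textbf{3.} Several ideas are borrowed. The mean flow driven by a travelling wave on a wall is classical in the theory of swimming \cite{Ta,Tu}. Fast oscillations are used to create new control directions in \cite{AS}. The use of Hardy's inequality near a wall follows the Leray--Hopf construction, see \cite{Ga}. The splitting of time in Section \ref{S5} is in the spirit of \cite{LR}, and the fast flushing in Section \ref{S6} is a simple case of Coron's return method \cite{CF}. Time-periodic feedback of square root size, with a weighted Lyapunov function, was used by Coron, Rivas and Xiang \cite{CRX} for the KdV equation. Chowdhury and Ervedoza \cite{CE} used second order terms for open-loop stabilization in a channel. The main new ingredient here is Proposition \ref{layer}, together with its iteration over nested scales.

\section{Beginning of the proof of Theorem \ref{T1}: a travelling wave in a half-plane}\label{S3}

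We work on the half-cylinder $(s,Z)\in(\R/2\pi\mathbb Z)\times(0,\infty)$ and write $\av\cdot$ for the mean in $s$. Put
\[
H^m_\beta=\{U:e^{\beta Z}U\in H^m\},\qquad\cE=\bigcap_{m\ge0,\ \beta<1/2}H^m_\beta .
\]
The space $\cE$ is stable under products, derivatives and multiplication by $Z$. Unknowns have components $U=(U^e,U^N,U^\perp,U^\theta)$, where $U^\perp$ is absent if $d=2$. We set
\begin{gather*}
\nabla_0P=(\partial_sP,\partial_ZP,0,0),\qquad\dv_0U=\partial_sU^e+\partial_ZU^N,\qquad U\cdot\nabla_0=U^e\partial_s+U^N\partial_Z,\\
\Delta_0=\partial_s^2+\partial_Z^2,\qquad L_0=-\partial_s-\cD\Delta_0 .
\end{gather*}
Only $U^N$ is constrained at $Z=0$. The other traces will become part of the control.

\begin{lem}\label{L1}
There is a linear map $\cR:(F,G)\mapsto(U,P)$, commuting with translations in $s$, such that
\begin{equation}\label{cell0}
L_0U+\nabla_0P=F,\qquad\dv_0U=G,\qquad U^N(s,0)=-\int_0^\infty\av G\,dZ .
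\end{equation}
It is bounded from $H^m_\beta\times H^{m+1}_\beta$ to $H^{m+2}_\beta\times H^{m+1}_\beta$ for all $m\ge0$ and $\frac14\le\beta\le\frac12$.
\end{lem}

\begin{proof}
For data independent of $s$, the equations are
\[
(U^N)'=G,\qquad P'=F^N+G',\qquad-(U^e)''=F^e,\qquad-(U^\perp)''=F^\perp,\qquad-\kappa(U^\theta)''=F^\theta .
\]
We integrate them from $Z=\infty$.

Now let the data have zero mean in $s$. Extend them to $Z\in\R$, with support in $Z>-1$, by an extension operator in $Z$ which is bounded on all Sobolev spaces. For $k\in\mathbb Z\setminus\{0\}$ and $|\beta|\le\frac12$,
\[
\operatorname{Re}\big(k^2+(\xi+i\beta)^2\big)\ge\tfrac34(k^2+\xi^2).
\]
So the Fourier multipliers $\Delta_0^{-1}$ and $L_0^{-1}$ gain two derivatives in the weighted spaces. Put
\[
P=\Delta_0^{-1}\big(\dv_0F+(\partial_s+\Delta_0)G\big),\qquad U=L_0^{-1}(F-\nabla_0P).
\]
Then $(\partial_s+\Delta_0)(\dv_0U-G)=0$, and hence $\dv_0U=G$. Finally write $U^N(s,0)=\sum_{k\ne0}c_ke^{iks}$ and let $h=\sum_{k\neq 0}|k|^{-1}c_ke^{iks-|k|Z}$. Adding the homogeneous solution $(\nabla_0h,\partial_sh)$ removes the normal trace.
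\end{proof}

\begin{lem}\label{L2}
There are $\alpha_1>0$ and a smooth family $(V_\alpha,\Pi_\alpha)$ in $\cE$, $|\alpha|\le\alpha_1$, vanishing at $\alpha=0$, such that $V_\alpha^\perp=V_\alpha^\theta=0$ and
\begin{equation}\label{cell}
L_0V_\alpha+(V_\alpha\cdot\nabla_0)V_\alpha+\nabla_0\Pi_\alpha=0,\quad\dv_0V_\alpha=0,\quad V^N_\alpha|_{Z=0}=0,\quad\int_0^\infty\av{V_\alpha^e}\,dZ=\alpha^2 .
\end{equation}
There are also continuous linear maps $\cR_\alpha:(F,G)\mapsto(U,P)$ on $\cE$, smooth in $\alpha$, which solve \eqref{cell0} with $L_0$ replaced by
\[
L_\alpha U=L_0U+(V_\alpha\cdot\nabla_0)U+(U\cdot\nabla_0)V_\alpha .
\]
Changing $\alpha$ to $-\alpha$ translates $(V_\alpha,\Pi_\alpha)$ by $\pi$ in $s$, and conjugates $\cR_\alpha$ by this translation.
\end{lem}

\begin{proof}
\textit{Step 1: existence.} Let $\mu=\mu_1-i\mu_2$ be the square root of $1-i$ with $\mu_1>0$. Then $\mu_1^2-\mu_2^2=1$ and $2\mu_1\mu_2=1$, so $\mu_1>1$. Put
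\[
\psi(Z)=e^{-Z}-e^{-\mu Z},\qquad\Psi=\operatorname{Re}(e^{is}\psi),\qquad V^1=(\partial_Z\Psi,-\partial_s\Psi,0,0).
\]
The first exponential gives a potential flow, and the second gives a field annihilated by $L_0$. Thus $V^1$, with a suitable pressure, solves \eqref{cell0} with zero data.

Let $\cR'$ be the $U$-component of $\cR$. For small $a$, the implicit function theorem in $H^2_{1/2}$ gives a unique small solution $V(a)$, smooth in $a$, of
\[
V=aV^1-\cR'\big((V\cdot\nabla_0)V,0\big).
\]
For $m\ge2$ the quadratic term maps $H^m_{1/2}$ to $H^{m+1}_{1/2}$. Hence $V(a)$ and its pressure are smooth in $a$ with values in every $H^m_{1/2}$, on the same interval of $a$. By uniqueness, $V^\perp=V^\theta=0$ and $V(-a)$ is the translate of $V(a)$ by $\pi$.

\step{2: the flux} The mean of the first equation gives $\av{V^e}'=\av{V^eV^N}$. Therefore
\[
q(a):=\int_0^\infty\av{V^e}\,dZ=-\int_0^\infty Z\av{V^eV^N}\,dZ .
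\]
This function is smooth and even, and $q(a)=q_2a^2+O(a^4)$ with
\[
2q_2=\operatorname{Im}\int_0^\infty Z\psi'\bar\psi\,dZ=\operatorname{Im}\Big[\frac1{(1+\bar\mu)^2}+\frac\mu{(1+\mu)^2}-\frac\mu{4\mu_1^2}\Big].
\]
Using $|1+\mu|^2=2\mu_1(\mu_1+1)$, we find
\[
2q_2=-\frac{\mu_2}{2\mu_1^2(\mu_1+1)}+\frac{\mu_2(\mu_1-1)}{2\mu_1^2(\mu_1+1)}+\frac{\mu_2}{4\mu_1^2}=\frac{3\mu_2(\mu_1-1)}{4\mu_1^2(\mu_1+1)}>0 .
\]
So $\alpha=a\sqrt{q(a)/a^2}$ is a smooth odd change of parameter near $0$. This gives \eqref{cell}.

\step{3: the linearized operator} Solve $U+\cR'((L_\alpha-L_0)U,0)=\cR'(F,G)$ by a Neumann series in $H^2_{1/4}$, where the perturbation has norm $O(\alpha)$. For $m\ge2$ the perturbation maps $H^m_{1/4}$ to $H^{m+1}_{1/2}$, smoothly in $\alpha$. By iteration $U\in\cE$, with smooth dependence on $\alpha$. Put $\cR_\alpha(F,G)=\cR(F-(L_\alpha-L_0)U,G)$. The symmetry follows from that of $V_\alpha$.
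\end{proof}

\section{Proof of Theorem \ref{T1}: replacing the normal velocity by nested wall layers}\label{S4}

A \emph{phase} on a connected open set $O\subset\Gt$ is a smooth function $\phi$ with $|\nabla_\Gamma\phi|=1$. Near each point of $\Gt$ there are $d-1$ phases with independent gradients. Take arc length if $d=2$, and the geodesic distances to two suitable nearby points if $d=3$.

\begin{prop}[One layer]\label{layer}
There is $\alpha_0>0$, depending only on $\Omega$ and $\kappa$, with the following property. Fix $T>0$, a phase $\phi$ on $O$ and a compact set $O_0\subset O$, and put $e=\nabla_\Gamma\phi$. For all integers $k\ge2$, $\ell\ge1$ there is $M=M(k,\ell)\ge k$, and for each $B\ge1$ there are $C,\delta_0>0$, such that the following holds.

Let $Y$ be a smooth solution of \eqref{sys} on $I=[t_0,t_1]$, $|I|\le T$, with control $\{v,u\}\in\cU(I)$. Let $\alpha$ be smooth on $I\times\Gamma$, with compact support in $\mathring I\times O_0$. Assume that
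\[
|\alpha|\le\alpha_0,\qquad A:=\norm\alpha_{C^M}\le B,\qquad\norm Y_{C^M}\le B .
\]
Then for $0<\delta\le\delta_0$ there is a smooth solution $Y^\delta$ on $I$, with control $\{v^\delta,u^\delta\}\in\cU(I)$. It equals $Y$ for $t$ near $t_0$, the two controls agree outside $\supp\alpha$, and
\begin{gather}
v^\delta\cdot n=v\cdot n-\dv_\Gamma(\alpha^2e),\label{la}\\
\norm{Y^\delta-Y}_{C^k(I\times\overline\Omega)}\le C(A\delta^{-2k-1}+\delta^\ell),\label{lb}\\
\norm{(Y^\delta-Y)(t_1)}_{C^k(\overline\Omega)}+\norm{Y^\delta-Y}_{C^k(I\times\{\operatorname{dist}(x,\Gamma)\ge\sqrt\delta\})}\le C(A^2\delta+\delta^\ell).\label{lc}
\end{gather}
\end{prop}

\noindent\textbf{Orientation.} Theorem \ref{T1} uses the fact that $\alpha_0$ is independent of $B$. Theorems \ref{T2} and \ref{T4} use the fact that the error \eqref{lc} is quadratic in $A$.

\begin{proof}
\textit{Step 1: fast variables.} Let $\varrho=\operatorname{dist}(x,\Gamma)$ and $N=-n$. Near $\Gamma$ write $x=x'+\varrho N(x')$ with $x'\in\Gamma$. Let $\chi(\varrho)$ be a cutoff to this neighborhood, equal to $1$ near $\varrho=0$. A \emph{profile} is a smooth $\cE$-valued function of $(t,x')$ supported in $\supp\alpha$. Its velocity components $U^e,U^N,U^\perp$ refer to the orthonormal frame $e,N,N\times e$. Put
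\[
[U](t,x)=\chi(\varrho)\,U\Big(t,x',\frac{\phi(x')}\delta-\frac t{\delta^2},\frac\varrho\delta\Big).
\]
Terms in which $\chi$ differs from $1$, or is differentiated, are $O(e^{-c/\delta})$. Apart from these, $\delta^2\partial_t$ acts on the Cartesian components of a profile as $-\partial_s+\delta^2\partial_t$. With $\mathcal S=\nabla_\Gamma N$, the operator $\delta\nabla$ acts as
\[
N\partial_Z+(\mathrm{Id}+\delta Z\mathcal S)^{-1}(e\partial_s+\delta\nabla_\Gamma)\sim\sum_{j\ge0}\delta^j\nabla_j,\qquad\nabla_0=e\partial_s+N\partial_Z,\quad\nabla_1=\nabla_\Gamma-Z(\mathcal Se)\partial_s .
\]
The coefficients of $\nabla_j$ are polynomial in $Z$ and independent of $s$. The powers of $Z$ in Taylor remainders are absorbed by the exponential decay of profiles.

\step{2: the expansion} We look for a formal solution $Y^{\rm out}+\delta^{-1}[U]$, with layer pressure $\delta^{-2}[P]$, where
\[
Y^{\rm out}=Y+\sum_{j\ge1}\delta^jY_j,\qquad(U,P)=\sum_{j\ge0}\delta^j(U_j,P_j).
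\]
For $j\ge1$, let $Y_j$ solve the linearized problem about $Y$ with
\begin{equation}\label{outer}
w_0=0,\qquad F=-\sum_{0<i<j}(Y_i\cdot\nabla)Y_{j-i},\qquad b=\{h_jN,0\},
\end{equation}
where $h_j$ is defined below. Then $Y^{\rm out}$ formally solves the differential equations in \eqref{sys}. The remaining terms give
\begin{gather*}
\delta^2(\partial_t-\cD\Delta)U+(U\cdot\delta\nabla)U+\{\delta\nabla P-\delta^2\gamma U^\theta e_d,0\}+\delta(Y^{\rm out}\cdot\delta\nabla)U+\delta^2(U\cdot\nabla)Y^{\rm out}=0,\\
\delta\nabla\cdot U=0 .
\end{gather*}
Expand $Y^{\rm out}$ and $\nabla Y^{\rm out}$ in powers of $\varrho=\delta Z$. The equations at order $\delta^0$ are solved by $(U_0,P_0)=(V_\alpha,\Pi_\alpha)$ with $\alpha=\alpha(t,x')$. At order $\delta^j$, $j\ge1$, they read
\[
L_\alpha U_j+\nabla_0P_j=F_j,\qquad\dv_0U_j=G_j:=-\sum_{i<j}\nabla_{j-i}\cdot U_i .
\]
Here $F_j$ is a polynomial, with smooth coefficients, in $Z$, in derivatives of $U_i,P_i$ for $i<j$, and in boundary traces of derivatives of $Y,Y_1,\dots,Y_{j-1}$. Each of its terms contains a profile as a factor, so $F_j$ is a profile. Define
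\[
(U_j,P_j)=\cR_\alpha(F_j,G_j)\quad(j\ge1),\qquad h_j=\int_0^\infty\av{G_{j+1}}\,dZ\quad(j\ge0).
\]
The terms are determined in the order $U_0,h_0,U_1,h_1,Y_1,U_2,h_2,Y_2,\dots$ By \eqref{cell0}, \eqref{cell} and $\av{V_\alpha^N}=0$,
\begin{equation}\label{traces}
U_0^N|_{Z=0}=0,\qquad U^N_{j+1}|_{Z=0}=-h_j,\qquad h_0=-\dv_\Gamma(\alpha^2e).
\end{equation}

To solve \eqref{outer} we need $\int_\Gamma h_j=0$. Once $U_0,\dots,U_j$ are known, let $\widetilde U=\cR'(0,G_{j+1})$ and consider the field
\[
\delta^{-1}\Big[\sum_{i\le j}\delta^iU_i+\delta^{j+1}\widetilde U\Big].
\]
Its divergence is $O(\delta^je^{-\varrho/(4\delta)})$, and its outward normal trace is $\sum_{i\le j}\delta^ih_i$. By the divergence theorem, $\sum_{i\le j}\delta^i\int_\Gamma h_i=O(\delta^{j+1})$ as $\delta\to0$. Hence all these integrals vanish.

\step{3: dependence on $\alpha$} We may assume $A>0$. Repeat the construction with $a\alpha/A$ in place of $\alpha$, where $|a|\le A$. Each term is obtained by finitely many differentiations, products, traces, applications of $\cR_{a\alpha/A}$ and solutions of \eqref{outer}. By Lemma \ref{L2} and Propositions \ref{A1} and \ref{A2}, any given finite set of norms of these terms, and of their first two derivatives in $a$, is bounded in terms of $B$ if $M$ is large enough. The bounds are independent of $I$.

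All of $U_j,P_j,Y_j$ vanish at $a=0$. By induction on $j$ and the symmetry in Lemma \ref{L2}, changing $a$ to $-a$ translates $U_j,P_j$ by $\pi$ in $s$ and leaves $h_j,Y_j$ unchanged. Taylor's formula at $a=0$ now gives, in all the norms needed below,
\begin{equation}\label{sizes}
U_j,P_j=O(A)\quad(j\ge0),\qquad Y_j=O(A^2)\quad(j\ge1).
\end{equation}

\step{4: an approximate solution} Let $m=m(k)\ge k$ be as in Proposition \ref{A2}. Put $J=\ell+10+2m+m(2m+1)$, and choose $M$ so that Step 3 covers all norms used with this $J$. Define
\[
Y^{\rm ap}=Y+\sum_{1\le j<J}\delta^jY_j+\delta^{-1}\sum_{0\le j\le J}\delta^j[U_j]+\{c,0\}.
\]
Leave out $c$ for a moment. By \eqref{traces}, the normal trace of the sum is exactly the right side of \eqref{la}. Its divergence therefore has zero mean, and it is $O(\delta^{J-1})$. At each time let $c$ be the solution of the stationary Stokes problem which cancels this divergence and vanishes on $\Gamma$.

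Then $Y^{\rm ap}$ is divergence free and equals $Y$ near $t_0$. Near $t_1$ the profiles and $c$ vanish. Let $F^{\rm ap}$ be the error that $Y^{\rm ap}$, with the corresponding truncated pressure, leaves in the first two equations of \eqref{sys}. The error without $c$ is $O(\delta^{J-2})$, and each derivative costs at most $\delta^{-2}$. Elliptic regularity gives $\norm c_{C^i}\le C\delta^{J-2i-3}$ for $i\le m+2$. Hence
\begin{equation}\label{res}
\norm{F^{\rm ap}}_{C^i}\le C\delta^{J-2i-7},\qquad\norm{Y^{\rm ap}}_{C^i}\le C\delta^{-2i-1},\qquad i\le m .
\end{equation}
By \eqref{sizes}, $Y^{\rm ap}$ satisfies the bounds \eqref{lb} and \eqref{lc}.

\step{5: stability} Lemma \ref{L2} gives $|\nabla_0V_\alpha|\le C_0|\alpha|e^{-Z/4}$, with $C_0$ independent of $B$, $\phi$ and $J$. All other contributions of the layer to the spatial gradient carry an extra factor $\delta$. Since $Z^2e^{-Z/4}\le9$,
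\[
|\nabla Y^{\rm ap}|\le C+(C_0\alpha_0+C\delta)\,\delta^{-2}e^{-\varrho/(4\delta)}\le C+9(C_0\alpha_0+C\delta)\varrho^{-2}.
\]
Let $C_H$ be the constant in Hardy's inequality $\int_\Omega\varrho^{-2}|w|^2\le C_H\int_\Omega|\nabla w|^2$ on $H^1_0(\Omega)$. We fix $\alpha_0\le\alpha_1$ so that
\[
9C_0C_H\alpha_0\le\tfrac14\min(1,\kappa).
\]
This choice depends only on $\Omega$ and $\kappa$.

Let $w$ be the maximal strong solution of \eqref{tr} about $Y^{\rm ap}$, with $F=-F^{\rm ap}$, $b=0$ and $w_0=0$. In the energy identity the transport terms vanish. For small $\delta$, the singular part of $\int|\nabla Y^{\rm ap}||w|^2$ is absorbed by the dissipation. Thus
\[
\frac d{dt}\norm w_{L^2}^2+\min(1,\kappa)\,E\le C\norm w_{L^2}^2+\norm{F^{\rm ap}}_{L^2}^2,\qquad E:=\norm{\nabla w}_{L^2}^2,
\]
with $C$ independent of $\delta$. Gronwall's lemma gives $\int E\,dt\le C\delta^{2J-14}$. The usual $H^1$ estimate, together with \eqref{res}, reads
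\[
E'+C^{-1}\norm w_{H^2}^2\le C\big(\delta^{-6}E+E^3+\norm{F^{\rm ap}}_{L^2}^2\big).
\]
As long as $E\le1$, direct integration gives $E(t)+\int\norm w_{H^2}^2\le C\delta^{2J-20}$. For small $\delta$ this keeps $E$ below $1$. So $w$ exists on all of $I$, and the equation yields $\norm w_{W(I)}\le C\delta^{J-10}$.

Since $w$ vanishes near $t_0$, Proposition \ref{A2} and \eqref{res} show that $w$ is smooth and
\[
\norm w_{C^k}\le C\delta^{-m(2m+1)}\delta^{J-10-2m}=C\delta^\ell .
\]
The solution $Y^\delta=Y^{\rm ap}+w$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The function $v\cdot n$ has compact support and zero integral on each component of $\Gt$. By the Poincar\'e lemma with compact supports, applied with $t$ as a parameter,
\[
v\cdot n=\dv_\Gamma Q
\]
for a tangent vector field $Q\in C_c^\infty(\mathring I\times\Gt)$. A partition of unity writes $Q$ as a finite sum of terms $q\nabla_\Gamma\phi$, where $\phi$ is a phase on some $O$ and $q\in C_c^\infty(\mathring I\times O)$. Choose $\zeta\in C_c^\infty(\mathring I\times O)$ equal to $1$ on $\supp q$. For any $\rho>0$,
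\begin{equation}\label{squares}
q\nabla_\Gamma\phi=\Big(\frac{\rho\zeta+q/\rho}2\Big)^2\nabla_\Gamma\phi+\Big(\frac{\rho\zeta-q/\rho}2\Big)^2\nabla_\Gamma(-\phi).
\end{equation}
A term $\alpha^2e$ is also the sum of $j$ copies of $(\alpha/\sqrt j)^2e$. Hence $Q$ is a finite sum $\sum_i\alpha_{(i)}^2\nabla_\Gamma\phi_i$ with $|\alpha_{(i)}|\le\alpha_0$.

Apply Proposition \ref{layer} to these terms one after another. At each stage the current solution is smooth, so the hypotheses hold with some finite $B$. We then choose $\delta$ so small that $\Omega_0\subset\{\varrho\ge\sqrt\delta\}$ and the right side of \eqref{lc} is at most $\eps$ divided by the number of terms. By \eqref{la}, the last solution has normal velocity $v\cdot n-\dv_\Gamma Q=0$.
\end{proof}

\section{Proof of Theorem \ref{T2}: local exact controllability from a small portion of the wall}\label{S5}

\noindent\textbf{Orientation.} An error of size $\eps$ can be removed by a normal control of size about $\eps$. We imitate that control by layers with $A\approx\sqrt\eps$, whose thicknesses are small powers of $\eps$. The new control is still small, and the new error is $\eps^{1+a}$. This gain outweighs the cost of control on shrinking time intervals.

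\begin{prop}\label{gain}
Let $\bar Y$ be a trajectory on $[0,T]$ and let $k\ge2$. There are $a,C_*>0$ and a compact set $O_0\subset\Gt$ with the following property. Let $I=[t_0,t_1]\subset[0,T]$ have length $\tau\le1$, let $0<\eps\le\exp(-C_*\tau^{-4})$, and let $\norm{w_0}_X\le\eps$. Then there is $b\in\Ut(I)$, supported in $I\times O_0$, such that \eqref{tr} about $\bar Y$ has a strong solution with
\[
\norm b_{C^k}+\norm w_{W(I)}\le\eps^{2/5},\qquad\norm{w(t_1)}_X\le\eps^{1+a}.
\]
\end{prop}

\begin{proof}
\textit{Step 1: parameters.} Fix a small coordinate cube $O\subset\Gt$ carrying $d-1$ phases with independent gradients. We shall use $L=2(d-1)$ layers. Put $k_L=k$ and define, for $i=L,\dots,1$,
\[
\eta_i=\frac1{20(2k_i+1)},\qquad\delta_i=\eps^{\eta_i},\qquad\ell_i=2/\eta_i,\qquad k_{i-1}=M(k_i,\ell_i).
\]
Put $\eta=\eta_1/2$, so that $2\eta\le\eta_i\le1/100$. Let $\sigma=\eps^{\eta/(2m)}$, where $m\ge1$ is an integer fixed in Step 3 and depending only on $k_0$.

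The constant $C_*$ is chosen last. If it is large, then each constant below, each fixed power of $1/\tau$, and the cost $C_\tau=\exp(C\tau^{-4})$ from Theorem \ref{A3} are at most $\sigma^{-1/8}$. In particular we may assume $\sigma\le\tau/24$.

\step{2: a smooth control with a normal component} Push $\Gamma$ outward by a small smooth bump compactly supported in $O$. This gives a smooth domain $\Omega'\supset\Omega$. Fix a ball $\omega\Subset\Omega'\setminus\overline\Omega$, and extend $\bar Y$ and $w_0$ by zero. The extension of $\bar Y$ is Lipschitz and divergence free. Theorem \ref{A3} gives a solution $w'$ of the linearized problem in $\Omega'$, forced only in $\omega$, with
\[
w'(t_0)=w_0,\qquad w'=0\ \text{ for }t\ge t_0+\tau/2,\qquad\norm{w'}_{W(I)}\le C_\tau\eps .
\]
Its trace $b'$ on $\Gamma$ has zero flux and is supported in a fixed compact subset of $O$.

Extend $b'$ by zero in time. Mollify it at scale $\sigma$ in time and in the coordinates of $O$, and delay it by $2\sigma$. The flux of the result is $O(\sigma\norm{b'}_{L^2})$ in $L^2(I)$. Remove this flux by subtracting a time-dependent multiple of a fixed normal field supported in $O$. We obtain $b^0\in\cU(I)$, supported in time in $[t_0+\sigma,t_0+5\tau/8]$, such that
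\begin{equation}\label{moll}
\norm{b^0}_{C^j}\le C_j\sigma^{-j-d}C_\tau\eps,\qquad\Big|\int_I\!\int_\Gamma(b^0-b')\cdot\psi\Big|\le C\sigma C_\tau\eps\,\norm\psi_{C^1([t_0,t_0+5\tau/8]\times\Gamma)} .
\end{equation}

Let $w^{\rm lin}$ solve the linearized problem in $\Omega$ with data $w_0,b^0$, and let $t_2=t_0+3\tau/4$. Let $\Phi$ solve the backward adjoint problem in $\Omega$, with zero boundary values, $\Phi(t_2)\in X$, and pressure $p$ of zero mean. Green's formula, applied to $w^{\rm lin}-w'$, gives
\begin{equation}\label{green}
\big(w^{\rm lin}(t_2),\Phi(t_2)\big)_H=-\int_{t_0}^{t_2}\!\int_\Gamma(b^0-b')\cdot\big(\cD\partial_n\Phi-\{pn,0\}\big).
\end{equation}
By Proposition \ref{A2}, the $C^1$ norm of the last factor on $t\le t_0+5\tau/8$ is at most $C\norm{\Phi(t_2)}_H$ times a fixed power of $1/\tau$. So \eqref{moll} bounds $w^{\rm lin}(t_2)$ in $H$. Smoothing on $[t_2,t_1]$ and the convention of Step 1 then give
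\[
\norm{w^{\rm lin}(t_1)}_X\le\sigma^{1/2}\eps .
\]

\step{3: the amplitudes} Let $I'=[t_0+\sigma/4,t_1]$ and $b^0=\{v^0,u^0\}$. Write $v^0\cdot n=\dv_\Gamma Q$ by integrating in one coordinate of the cube $O$ at a time. This operation is bounded on each $C^j$ and preserves the support in time. Apply \eqref{squares} with $\rho=\sqrt\eps$ and with a cutoff $\zeta\in C_c^\infty(\mathring I'\times O)$ satisfying $\norm\zeta_{C^j}\le C_j\sigma^{-j}$. We get
\[
Q=\sum_{i=1}^L\alpha_{(i)}^2\nabla_\Gamma\phi_i,
\]
with spatial supports in a fixed compact set $O_0\subset O$.

Let $w^0$ solve the nonlinear problem \eqref{tr} with data $w_0,b^0$. By \eqref{moll} and Propositions \ref{A1} and \ref{A2}, there is $m$, depending only on $k_0$, such that $w^0$ exists on $I$ whenever $\sigma^{-m}\eps$ is small, and
\begin{gather*}
\norm{w^0}_{W(I)}+\norm{w^0}_{C^{k_0}(I'\times\overline\Omega)}\le\sigma^{-m}\eps,\qquad\norm{w^0-w^{\rm lin}}_{W(I)}\le(\sigma^{-m}\eps)^2,\\
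\norm{\alpha_{(i)}}_{C^{k_0}}\le\sigma^{-m}\sqrt\eps .
\end{gather*}
This fixes $m$. Since $\sigma^{-m}=\eps^{-\eta/2}$, the smallness condition holds, and the amplitudes satisfy $A^2\le\eps^{1-\eta}$.

\step{4: the layers} Start from $\bar Y+w^0$ on $I'$. Apply Proposition \ref{layer} successively for $i=1,\dots,L$, with $\alpha_{(i)},\phi_i,k_i,\ell_i,\delta_i$ and $B=\norm{\bar Y}_{C^{k_0}}+1$. By \eqref{lb}, the $i$-th layer changes the solution in $C^{k_i}$ by at most
\[
C\big(\eps^{1/2-\eta/2-1/20}+\eps^2\big)\le C\eps^{0.44}.
\]
The sequence $k_i$ is nonincreasing. Hence the solution after $i$ layers is still bounded by $B$ in $C^{k_i}$, which is the hypothesis for the next layer. By \eqref{lc}, each layer changes the value at $t_1$ by at most $C(\eps^{1-\eta+\eta_i}+\eps^2)\le C\eps^{1+\eta}$.

The last solution has a tangential control. It agrees with $\bar Y+w^0$ near the left end of $I'$, so it continues to a strong solution $\bar Y+w$ on $I$. The first estimate of the proposition follows, and
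\[
\norm{w(t_1)}_X\le\eps^{1+\eta/(4m)}+\eps^{2-\eta}+C\eps^{1+\eta}\le\eps^{1+a},\qquad a=\eta/(8m).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume $T\le1$, since the control can be switched off once $\bar Y$ is reached. Let $\eps=\norm{Y_0-\bar Y(0)}_X>0$ and $\vartheta=(1+a)^{-1/4}$. Divide $[0,T)$ into consecutive intervals $I_j$ of lengths $\tau_j=T(1-\vartheta)\vartheta^j$, $j\ge0$, and put $\eps_j=\eps^{(1+a)^j}$.

If $\eps\le r:=\exp(-C_*\tau_0^{-4})$, then $\eps_j\le\exp(-C_*\tau_j^{-4})$ for every $j$. So Proposition \ref{gain} applies on each $I_j$ in turn, with $\eps_j$ in place of $\eps$. The controls have disjoint supports and $C^k$ norms at most $\eps_j^{2/5}$, and $\sum_j\eps_j^{2/5}<\infty$. Their sum is therefore $C^k$ on $[0,T]\times\Gamma$. The corresponding $w=Y-\bar Y$ belongs to $W([0,T])$ and vanishes at $T$.
\end{proof}

\section{Proof of Theorem \ref{T3}: global exact controllability in arbitrary time}\label{S6}

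Let $\widehat Y$ be the uncontrolled solution starting from $Y_0$. It exists on some $[0,5t_*]$ with $5t_*<T$, and it is smooth on $I=[t_*,5t_*]$. By Theorems \ref{T1} and \ref{T2}, it suffices to find smooth solutions on $I$, with controls in $\cU(I)$, which start at $\widehat Y(t_*)$ and end arbitrarily close to $\bar Y(5t_*)$ in $X$.

\step{1: extension} Extend $\widehat Y$ and $\bar Y$ on $I$ to smooth divergence free pairs vanishing outside a ball $\mathcal O\supset\overline\Omega$. To do this, take smooth extensions with compact support in $\mathcal O$. Their divergences vanish to infinite order on $\Gamma$ and have zero integral on each component of $\mathcal O\setminus\overline\Omega$. Bogovskii's operator \cite[Chapter III]{Ga} removes them. Extend also the pressures and $F_*=\{f,g\}$, with support in $\mathcal O$.

Choose $\xi\in\R^d$ with $|\xi|>\operatorname{diam}\mathcal O$, and work on a flat torus much larger than $|\xi|$. The pair
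\[
Z^0(t,x)=\widehat Y(t,x)+\bar Y(t,x+\xi)
\]
solves the Boussinesq equations on the torus with some smooth right side $F^0$. We have $F^0=F_*$ on $\Omega$, and $F^0=F_*(\cdot+\xi)$ on $\Omega-\xi$.

\step{2: fast translation} For small $\tau$, let $\xi_\tau(t)$ be a smooth path in the segment $[0,\xi]$, equal to $0$ for $t\le2t_*$ and to $\xi$ for $t\ge2t_*+\tau$. Let $0\le\beta_\tau(t)\le1$ be smooth, equal to $1$ on $[2t_*,2t_*+\tau]$, and supported within distance $\tau$ of this interval. Put
\[
F^\tau=(1-\beta_\tau)F^0+\beta_\tau F_*(\cdot+\xi_\tau).
\]
Then $F^\tau\to F^0$ in $L^2(I;H^j)$ for every $j$ as $\tau\to0$. By continuous dependence of smooth solutions on the torus, the solution $Z^\tau$ with right side $F^\tau$ and $Z^\tau(t_*)=Z^0(t_*)$ exists on $I$ for small $\tau$, and tends to $Z^0$ in every $C(I;H^j)$. On $[3t_*,5t_*]$ we have $F^\tau=F^0$, so the time derivatives converge there as well.

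For $x\in\Omega$ and all $t\in I$ we have $F^\tau(t,x-\xi_\tau(t))=F_*(x)$. Therefore
\[
Y^\tau(t,x)=Z^\tau(t,x-\xi_\tau(t))+\{\xi_\tau'(t),0\}
\]
solves the differential equations of \eqref{sys} in $\Omega$, with $-\xi_\tau''\cdot x$ added to the pressure. It equals $\widehat Y$ near $t_*$. Its flux through each component of $\Gamma$ is zero, because it is divergence free in all of $\mathcal O$.

\step{3: switching off} On $[3t_*,5t_*]$, $Y^\tau\to\bar Y$ in $C^\infty$, so its boundary values tend to zero. Multiply them by a fixed cutoff, equal to $1$ for $t\le4t_*$ and to $0$ near $5t_*$. Apply Propositions \ref{A1} and \ref{A2} about $Y^\tau$ on $[3t_*,5t_*]$. For small $\tau$, the resulting control in $\cU(I)$ has a smooth solution, whose final value tends to $\bar Y(5t_*)$ in $X$. \qed

\section{Proof of Theorem \ref{T4}: exponential decay with a finite dimensional tangential feedback}\label{S7}

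The linearized operator $\mathbb A$ about $Y_e$ has compact resolvent and generates an analytic semigroup $S(t)$ on $H$ and on $X$; see \cite{LPT1}. Let $L_tb$ be the solution at time $t$ of the linearized problem with control $b$ and zero initial value. Call a control \emph{separated} if it is a finite sum of products of a scalar function of $t$ and a tangential pair depending on $x$, both smooth with compact support. Separated controls are dense in $\Ut(I)$ for the $C^2$ norm.

\step{1: spectral decomposition} Let $P$ be the real spectral projection of $\mathbb A$ for the eigenvalues with real part at least $-2\gamma_0$. The space $E=PH\subset X$ is finite dimensional, and
\[
\norm{S(t)(1-P)}_{\mathcal L(X)}\le Ce^{-2\gamma_0t}.
\]
Green's formula, as in \eqref{green}, gives $PL_tb=\int_0^tS(t-t')\mathbb Bb(t')\,dt'$, where $\mathbb B$ is a linear map from tangential boundary pairs to $E$. Let $E_c$ be the smallest $\mathbb A$-invariant subspace containing the range of $\mathbb B$. By Kalman's theorem, $E_c$ is the set of all $PL_1b$ with $b\in\Ut([0,1])$ separated.

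Choose a complement $E_1$ of $E_c$ in $E$. Let $\Pi$ be the projection of $H$ onto $E_1$ along $E_c\oplus(1-P)H$. Then
\begin{equation}\label{Pi}
\Pi S(t)=\Pi S(t)\Pi,\qquad\Pi L_tb=0\quad\text{for }b\in\Ut([0,t]).
\end{equation}
Choose a bounded linear map $\mathsf K$ of finite rank, from $H$ to separated controls on $[0,1]$, such that $S(1)(P-\Pi)w+PL_1\mathsf Kw=0$. For $T\ge1$ we obtain
\begin{equation}\label{rho}
\norm{S(T)(1-\Pi)w+L_T\mathsf Kw}_X\le\rho\norm w_X,\qquad\rho=Ce^{-2\gamma_0T}.
\end{equation}
Fix $T$ so that $5\rho^2\le e^{-2\gamma_0T}$. From now on constants may depend on $T$. They depend on the parameter $\eps$ below only if so indicated.

\step{2: controls for the missing directions} Let $\xi_1,\dots,\xi_J$ list the vectors of a basis of $E_1$ and their negatives. If $E_1=0$, this step is empty. Divide $[0,1]$ into consecutive intervals $I_i=[t_{i-1},t_i]$, $1\le i\le J$.

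Let $\eps$ be small. Start \eqref{tr} about $Y_e$ from $\eps\xi_i$, and use the control of Proposition \ref{gain} on $I_i$ and no control elsewhere. Write this control as $\sqrt\eps\,\beta_i$, and put $w_i(t)=L_t\beta_i$. Then
\begin{equation}\label{q1}
\norm{\beta_i}_{C^2}+\norm{w_i}_{W([0,T])}\le C\eps^{-1/10}.
\end{equation}
The nonlinear solution is $O(\eps^{1+a})$ in $X$ on $[t_i,T]$. By Proposition \ref{A1}, it also equals
\[
\eps S(t)\xi_i+\sqrt\eps\,w_i+\eps\cB(w_i,w_i)+O(\eps^{6/5}).
\]
Evaluating at $t_i$ gives $\sqrt\eps\,\norm{w_i(t_i)}_X\le C\eps^{4/5}$. Next evaluate at $T$, apply $\Pi$ and use \eqref{Pi}. With $a'=\min(a,1/5)$ we find
\begin{equation}\label{q2}
\norm{w_i}_{W([t_i,T])}\le C\eps^{3/10},\qquad\big|\Pi S(T)\xi_i+\Pi\cB(w_i,w_i)(T)\big|\le C\eps^{a'}.
\end{equation}
By density, and after enlarging $C$, we may take each $\beta_i\in\Ut(I_i)$ separated while keeping \eqref{q1} and \eqref{q2}. If $i<j$, then $w_j$ vanishes before $t_i$. Therefore
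\begin{equation}\label{q3}
\norm{\cB(w_i,w_j)}_{W([0,T])}\le C\eps^{3/10-1/10}=C\eps^{1/5},\qquad i\ne j .
\end{equation}

\step{3: the feedback} For $w\in X$ write $\Pi w=\sum_ix_i\xi_i$, where the $x_i\ge0$ are the positive and negative parts of the coordinates of $\Pi w$. On one period, starting from the state $w$, use the control
\[
b=\mathsf Kw+\sum_i\sqrt{x_i}\,\beta_i .
\]
This law has the form \eqref{fb}. Put $x=\sum_ix_i$ and $R=\norm w_X$, and let $x_+,R_+$ be the same quantities at time $T$.

The solution of the linearized problem is $S(t)w+L_t\mathsf Kw+\sum_i\sqrt{x_i}\,w_i$, and its first two terms are $O(R)$. For small $R^2+x$, Proposition \ref{A1} and \eqref{Pi}--\eqref{q3} give
\begin{align*}
R_+&\le\rho R+C\eps^{3/10}\sqrt x+C_\eps(R^2+x),\\
x_+&\le C\eps^{a'}x+C\eps^{-1/10}R\sqrt x+CR^2+C_\eps(R^2+x)^{3/2}.
\end{align*}
For small $\eps$, Young's inequality then yields, with $C_1$ independent of $\eps$,
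\begin{align*}
R_+^2&\le3\rho^2R^2+C_1\eps^{3/5}x+C_\eps(R^2+x)^2,\\
x_+&\le2\rho^2x+C_1\eps^{-1/5}R^2+C_\eps(R^2+x)^{3/2}.
\end{align*}

\step{4: decay} Define $\mathcal V=x+\Lambda R^2$ with $\Lambda=C_1\rho^{-2}\eps^{-1/5}$. Since $\Lambda C_1\eps^{3/5}=O(\eps^{2/5})$, we can fix $\eps$ so that this number is at most $2\rho^2$. Then, for small $\mathcal V$,
\[
\mathcal V_+\le4\rho^2\mathcal V+C_\eps\mathcal V^{3/2}\le5\rho^2\mathcal V\le e^{-2\gamma_0T}\mathcal V .
\]
So the closed loop can be solved period by period, and $\mathcal V(jT)\le e^{-2\gamma_0jT}\mathcal V(0)$. On the $j$-th period the state in $W$ and the control in $C^2$ are bounded by $C\mathcal V(jT)^{1/2}$. Finally $\mathcal V(0)\le C\norm{Y_0-Y_e}_X$. This proves \eqref{decay}. \qed

\section{Proof of Theorem \ref{T5}: an unstable mode that tangential controls do not see}\label{S8}

\noindent\textbf{Orientation.} For a circular flow, \eqref{ucp} reduces to an ordinary differential equation in the radius. We regard the flow profile as a bilinear control in that equation, and steer its regular solution to the over-determined boundary values.

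\step{1: reduction} Use polar coordinates $(r,\vartheta)$ and write $x^\perp=(-x_2,x_1)$. Let $y_e=\omega(r)x^\perp$ with a real $\omega\in C_c^\infty(0,1)$. This is an equilibrium for $f=-\Delta y_e+(y_e\cdot\nabla)y_e$. Let $\varphi=\nabla^\perp\Psi$. Since the disk is simply connected, the differential equation in \eqref{ucp} is equivalent to its curl,
\[
\Delta^2\Psi=\lambda\Delta\Psi-\partial_\vartheta\big[\omega\Delta\Psi+2\omega'(\Psi_r-\Psi/r)\big].
\]
Take $\Psi=\operatorname{Re}(\psi(r)e^{-i\vartheta})$. Put $t=\log r$, $D=d/dt$ and $V=r^2\omega$, and define
\[
X_1=\psi'-\psi/r,\qquad X_2=r\psi''+\psi'-\psi/r=(D+2)X_1 .
\]
After multiplication by $r^3$, the equation becomes
\[
D(D-2)X_2=\lambda r^2X_2+i\big(2D(VX_1)-VX_2\big).
\]
Let $X_3=(D-2)X_2-2iVX_1$, and let $E_{jk}$ be the matrix units. The vector $\mathbf X=(X_1,X_2,X_3)$ satisfies
\begin{equation}\label{ode}
\begin{gathered}
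D\mathbf X=(\mathsf A+V\mathsf B+\lambda e^{2t}E_{32})\mathbf X,\\
\mathsf A=\operatorname{diag}(-2,2,0)+E_{12}+E_{23},\qquad\mathsf B=i(2E_{21}-E_{32}).
\end{gathered}
\end{equation}
Conversely, $X_1=r(\psi/r)'$ determines $\psi$ up to a multiple of $r$, which we fix by $\psi(1)=0$. The boundary conditions in \eqref{ucp} then say that $X_1=X_2=0$ at $t=0$.

Near the origin, where $V=0$, we use the solution $\mathbf X$ associated with
\[
\psi_\lambda=16\lambda^{-3/2}\big(I_1(\sqrt\lambda\,r)-\tfrac12\sqrt\lambda\,r\big),
\]
where $I_1$ is the modified Bessel function. It gives a smooth nonzero $\Psi$. As $\lambda\to0$ we have $\psi_\lambda\to r^3$, for which $\mathbf X=2e^{2t}(1,4,0)$. It remains to find a real $V\in C_c^\infty(-\infty,0)$ and $\lambda>0$ such that this solution represents the point $[0:0:1]\in\CC P^2$ at $t=0$.

\step{2: controllability for $\lambda=0$} Let $\Sigma\subset SL_3(\CC)$ be the semigroup generated by $e^{t(\mathsf A+V\mathsf B)}$, $t\ge0$, $V\in\R$. Let $\mathfrak c$ be the set of $\mathsf M$ in the real Lie algebra generated by $\mathsf A,\mathsf B$ such that $e^{t\mathsf M}\in\overline\Sigma$ for all $t\ge0$. We use the following standard facts on this Lie saturate \cite{JK,J}:
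\begin{itemize}
\item $\mathfrak c$ is a closed convex cone, and $\mathfrak e=\mathfrak c\cap(-\mathfrak c)$ is a real Lie algebra;
\item $e^{\ad\mathsf M}\mathfrak c\subset\mathfrak c$ for $\mathsf M\in\mathfrak e$;
\item if $\mathfrak e=\mathfrak{sl}_3(\CC)$, then $\Sigma=SL_3(\CC)$.
\end{itemize}
Clearly $\mathsf A\in\mathfrak c$ and $\mathsf B\in\mathfrak e$. Suppose that $\mathsf M\in\mathfrak e$ and that $e^{t\ad\mathsf M}\mathsf A$ is a nonconstant polynomial in $t$ modulo $\mathfrak e$. If its degree is odd, letting $t\to\pm\infty$ shows that its leading coefficient lies in $\mathfrak e$. If $\CC\mathsf M\subset\mathfrak e$ and we work modulo a complex subspace of $\mathfrak e$, we may let $t\to\infty$ along complex rays. We then get all complex multiples of the leading coefficient, whatever the degree. We apply these observations in turn.
\begin{enumerate}
\item $(\ad\mathsf B)^3\mathsf A=-18iE_{31}$ and $(\ad\mathsf B)^4\mathsf A=0$. Hence $iE_{31}\in\mathfrak e$.
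\item With $\mathsf G=E_{32}-E_{21}$, we have $e^{t\ad E_{31}}\mathsf A=\mathsf A+t(\mathsf G-2E_{31})$. Imaginary $t$ gives $i\mathsf G\in\mathfrak e$. Together with $\mathsf B$ this gives $iE_{21},iE_{32}\in\mathfrak e$, and their bracket gives $E_{31}\in\mathfrak e$. So $\CC E_{31}\subset\mathfrak e$, and then $\CC\mathsf G\subset\mathfrak e$.
\item Modulo $\CC E_{31}$, $(\ad\mathsf G)^2\mathsf A=-3(E_{21}+E_{32})$ and the higher powers vanish. So $\mathfrak e$ contains all strictly lower triangular matrices.
\item Modulo these, $e^{t\ad E_{21}}\mathsf A=\mathsf A+t(E_{22}-E_{11})$ and $e^{t\ad E_{32}}\mathsf A=\mathsf A+t(E_{33}-E_{22})$. So $\mathfrak e$ contains all traceless diagonal matrices.
\item Conjugating $\mathsf A$ by diagonal matrices gives $z_1E_{12}+z_2E_{23}\in\mathfrak c$ for all nonzero complex $z_1,z_2$. Since $\mathfrak c$ is closed, $\CC E_{12}+\CC E_{23}\subset\mathfrak e$.
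\end{enumerate}
Thus $\mathfrak e=\mathfrak{sl}_3(\CC)$ and $\Sigma=SL_3(\CC)$.

\step{3: smooth $V$ and positive $\lambda$} By the accessibility theorem \cite[Chapter 3]{J}, some product $\prod_je^{\tau_j(\mathsf A+V_j\mathsf B)}$ is a submersion into $SL_3(\CC)$, as a function of the durations $\tau_j>0$, at some point. Since $\Sigma$ is the whole group, we can append further factors so that the product maps $[1:4:0]$ to $[0:0:1]$ at that point.

Place the corresponding piecewise constant $V$ on an interval ending at $t=0$, and put $V=0$ before it. Recall that $(1,4,0)$ is an eigenvector of $\mathsf A$. For $\lambda=0$, the map from the durations to $[\mathbf X(0)]\in\CC P^2$ is a submersion at the chosen point. It therefore restricts to a diffeomorphism from a small closed four dimensional ball onto a neighborhood of $[0:0:1]$.

Now shift $V$ slightly to the left, mollify it, and take $\lambda>0$ small. Solutions of \eqref{ode} on a bounded interval depend continuously on $V\in L^1$, on $\lambda$ and on the initial value. So the new endpoint map is continuous and uniformly close to the old one on the ball. By invariance of the Brouwer degree, it still takes the value $[0:0:1]$. This proves \eqref{ucp}.

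\step{4: the obstruction} Let $y$ be a strong solution with $y\cdot n=0$ on $\Gamma$, and put $z=y-y_e$. Multiply its equation by $\varphi$. All boundary terms vanish, because $\varphi=0$, $\nabla\varphi=0$ and $z\cdot n=0$ on $\Gamma$. Hence
\[
\frac d{dt}(z,\varphi)=\lambda(z,\varphi)+\int_\Omega z\cdot(z\cdot\nabla)\varphi\,dx .
\]
For the linearized problem the integral is absent, so $(z,\varphi)=e^{\lambda t}(z(0),\varphi)$ for every tangential control. For the nonlinear problem, suppose that $R=\sup_t\norm{z(t)}_{L^2}$ is finite. Multiplying by $e^{-\lambda t}$ and integrating over $(0,\infty)$ gives
\[
|(z(0),\varphi)|\le\lambda^{-1}\norm{\nabla\varphi}_{L^\infty}R^2 .
\]
For $z(0)\in\R\varphi$ this is \eqref{lower}. \qed

\appendix
\section{Auxiliary results: strong solutions, smoothing and the cost of interior null controls}\label{app}

In the first two statements, $I=[t_0,t_1]$ has length at most $T$, and $Y$ is any smooth divergence free pair on $I$. The boundary value $b$ is smooth, has zero total flux, and vanishes for $t$ near $t_0$. Constants may depend on $T$, but not otherwise on $I$.

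\begin{prop}\label{A1}
Let $\mathsf d=\norm{w_0}_X+\norm F_{L^2(I\times\Omega)}+\norm b_{C^2}$. The linearized problem has a unique solution $w_1\in W(I)$, and $\norm{w_1}_{W(I)}\le C\mathsf d$. Let $\cB(w,w')$ be its solution for $F=-(w\cdot\nabla)w'$, $w_0=0$, $b=0$. Then
\[
\norm{\cB(w,w')}_{W(I)}\le C\norm{(w\cdot\nabla)w'}_{L^2(I\times\Omega)}\le C\norm w_{W(I)}\norm{w'}_{W(I)} .
\]
If $\mathsf d\le c$, then \eqref{tr} has a unique strong solution, and $w=w_1+\cB(w_1,w_1)+O(\mathsf d^3)$ in $W(I)$. The constants depend on $Y$ only through a bound for $\norm Y_{C^1}$.
\end{prop}

This follows from maximal $L^2$-regularity for the Stokes and heat equations, after subtracting the stationary lifting of $b$, and from the contraction principle applied to $w=w_1+\cB(w,w)$.

\begin{prop}\label{A2}
If $F$ is smooth, a strong solution of \eqref{tr} is smooth for $t>t_0$. For each $k$ there are $m=m(k)\ge k$ and $C$, independent of $Y$, with the following property. Suppose that $B\ge1$ and
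\[
\norm Y_{C^m}\le B,\qquad\norm w_{W(I)}+\norm F_{C^m}+\norm b_{C^m}\le\eps\le1 .
\]
Then, for $0<\sigma<\min(1,|I|)$,
\[
\norm w_{C^k([t_0+\sigma,t_1]\times\overline\Omega)}\le C(B/\sigma)^m\eps .
\]
If $w$ vanishes near $t_0$, then $\norm w_{C^k(I\times\overline\Omega)}\le CB^m\eps$. The same holds for the linearized problem and, with time reversed, for its adjoint. For $F=0$, $b=0$ and fixed $Y$, these linear flows map $H$ to $X$ over a time $\sigma$ with norm $O(\sigma^{-1/2})$.
\end{prop}

Smoothness is classical \cite{Te}. We recall why the constants are polynomial. Subtract the lifting of $b$. Let $|w|_j$ be the sum of the norms of $\partial_t^iw$ in $L^2(H^{2j-2i})$, $i\le j$, and in $L^\infty(H^{2j-2i-1})$, $i<j$. For a solution of the Stokes and heat equations which vanishes near the initial time, $|w|_{j+1}$ is bounded by the $L^2$-in-time part of the norm $|\cdot|_j$ of the right side. For $j\ge1$ and $d\le3$, the Sobolev and Agmon inequalities bound this part of $|(w\cdot\nabla)w'|_j$ by
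\[
C\,|w|_j\,|w'|_j^{1/4}\,|w'|_{j+1}^{3/4}.
\]
Apply this to $((Y+w)\cdot\nabla)(\zeta w)$, where $\zeta$ is a time cutoff at scale $\sigma$. Young's inequality bounds $|\zeta w|_{j+1}$ by $|w|_j+|F|_j$ times a polynomial in $B$, $1/\sigma$ and $|w|_j$, with norms taken on the support of $\zeta$. Induction on $j$ with nested cutoffs gives the estimate. No cutoff is needed if $w$ vanishes near $t_0$.

\begin{thm}[\cite{Gu}; \cite{FGIP} for Navier--Stokes]\label{A3}
Let $\Omega'\subset\R^d$, $d=2,3$, be a smooth bounded connected domain, and let $\omega\subset\Omega'$ be open and nonempty. Let $Y$ be Lipschitz on $[0,\tau]\times\overline{\Omega'}$, $\tau\le1$, divergence free and zero on the boundary. For each $w_0\in H(\Omega')$ there is $F\in L^2$, supported in $[0,\tau]\times\overline\omega$, such that the solution of the linearized problem about $Y$ with $b=0$ vanishes at time $\tau$, and
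\[
\norm F_{L^2}\le\exp(C\tau^{-4})\norm{w_0}_{L^2}.
\]
Here $C$ depends only on $\Omega'$, $\omega$, $\kappa$, $\gamma$ and a bound for the Lipschitz norm of $Y$.
\end{thm}

This is the dual form of the Carleman estimates in these references. Their weights have the time factor $t^{-4}(\tau-t)^{-4}$, their large parameter may be taken of order $\tau^4+\tau^8$, and $Y$ enters only through bounds for $Y$ and $Y_t$. If $w_0\in X(\Omega')$, maximal regularity gives a bound of the same form for the solution in $W$, in terms of $\norm{w_0}_X$. Any fixed power of $1/\tau$ in the exponent would serve in Section \ref{S5}.

\end{document}
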